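\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmrk}[thrm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\Col}{\mathcal{C}}
\newcommand{\Cc}{C_c^{\infty}}
\newcommand{\curl}{\nabla\wedge}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\pa}{\partial}

\begin{document}
\title{Controllability of no-slip Boussinesq flows through the temperature, uniformly at high Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Boussinesq system with no-slip walls in a bounded planar domain, or a periodic channel, with analytic boundary. We prove that a heat source supported in an arbitrary open set steers any smooth compactly supported state, in arbitrarily short time, as close as desired to any target, and that one and the same control does so for all sufficiently small viscosities and diffusivities of bounded ratio. The cost of approximate controllability therefore stays bounded in the inviscid limit. The same holds for the Navier--Stokes equations with a purely vertical localized force. The proof constructs controlled ideal flows that are large in the bulk but almost at rest along the walls, and shows that such flows are inviscid limits of no-slip flows, however large they are in the bulk.

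\begin{center}
\textbf{Keywords}\\ Boussinesq system, approximate controllability, no-slip condition, inviscid limit\\[6pt]
\textbf{MSC2020}\\ 35Q30, 35Q35, 76B75, 76D10, 76D55, 93B05
\end{center}
\end{abstract}

\section{Introduction}

A buoyant fluid can be steered close to any state by heating and cooling it in a strip. This was proved by Nersesyan and Rissel \cite{NR} on the flat torus, and by Rissel \cite{R1} in a periodic channel with frictionless walls. Two features separate these theorems from the convection problems behind them. First, real fluids stick to the walls, where the fast reference flows used in both proofs would create strong boundary layers. Second, the Boussinesq model is valid only for moderate temperature variations, whereas the viscosity and the diffusivity of most convective flows are tiny in units adapted to buoyancy. One thus needs controls that do not grow as these parameters tend to zero. The second demand goes back to J.-L.~Lions, whose conjectures on the Navier--Stokes equations were guided by the idea that turbulence should make control cheaper rather than more expensive \cite{Lions}. Here we meet both demands at once. In a general planar container with no-slip walls, we construct a localized heat source that reaches the target and does not depend on the viscosity, as long as the latter is small. The obstacles are: 1) heating produces no horizontal force; 2) the control zone may be small and far from the walls; 3) the states are large; 4) boundary layers cannot be left to dissipate; 5) it is not known in general whether no-slip flows converge to ideal ones.

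Let $\D$ be a bounded connected open subset of $\R^2$, or of the cylinder $\R\times\mathbb{T}$, lying on one side of its boundary $\Gamma$. We assume that $\Gamma$ consists of finitely many disjoint real-analytic closed curves. This includes the channel $(-1,1)\times\mathbb{T}$ of \cite{R1}. Given a nonempty open set $\omega\subset\D$, the velocity $u$, temperature $\theta$, and pressure $p$ obey
\begin{equation}\label{eq:B}
\begin{gathered}
\pa_t u-\nu\Delta u+(u\cdot\nabla)u+\nabla p=\theta e_2,\qquad \nabla\cdot u=0,\\
\pa_t\theta-\tau\Delta\theta+(u\cdot\nabla)\theta=\eta,\\
u|_\Gamma=0,\qquad \pa_n\theta|_\Gamma=0,\qquad (u,\theta)(\cdot,0)=(u_0,\theta_0).
\end{gathered}
\end{equation}
Here $e_2=(0,1)$, $n$ is the outward unit normal, $\nu>0$ is the viscosity, $\tau>0$ is the diffusivity, and the control $\eta$ is supported in $\omega$.

For no-slip walls, local controllability of \eqref{eq:B} through the temperature was obtained in \cite{FGIP,Carreno}. Besides \cite{NR,R1}, global results for the Boussinesq system include \cite{FSS} for ideal fluids, \cite{CFLMS} for Navier slip conditions, and \cite{R2} for finite-dimensional forces on the torus; these three works act on both equations. For the Navier--Stokes equations, the Navier slip version of Lions' controllability problem was solved in \cite{CMS}, following \cite{CoronNS}. For no-slip walls, global null controllability was reached in \cite{CMSZ,LSZ} with the help of a small extra force acting in the whole domain. In \cite{CMS,CMSZ,LSZ} the viscosity is fixed and the boundary layer is given time to decay, a mechanism that disappears as $\nu\to0$. We know of no earlier global controllability result for no-slip flows that is uniform in the viscosity.

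Our approach leads to the inviscid limit problem. Convergence to the ideal flow is known for short times when the data are analytic \cite{SC,WWZ}, have vorticity supported away from the wall \cite{Maekawa,FTZ}, or are analytic near the wall \cite{KVW,BNNT}. For less regular data, boundary layers can be unstable \cite{Grenier}. The time of validity in these convergence theorems depends on the size of the flow in the whole domain, so they do not apply to a flow that carries the fluid through $\omega$. The unconditional bound of \cite{VY} contains the exponential of the total strain, and is too large for the same reason. Theorem~\ref{thm:limit} below, which may be of independent interest, requires smallness only near the wall.

\subsection{Main result}

Let $\mathcal{V}$ be the space of divergence-free fields in $\Cc(\D;\R^2)$. Its closure $H$ in $L^2$ consists of the divergence-free fields tangent to $\Gamma$. We write $\|\cdot\|$ and $\|\cdot\|_m$ for the norms of $L^2(\D)$ and $H^m(\D)$.

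\begin{thrm}[Main result]\label{thm:main}
The system \eqref{eq:B} is approximately controllable through the temperature, uniformly at high Reynolds number. More precisely, fix
\begin{itemize}
\item a nonempty open set $\omega\subset\D$, a bound $P\geq1$, and an accuracy $\varepsilon>0$,
\item an initial state $(u_0,\theta_0)\in\mathcal{V}\times\Cc(\D)$ and a target $(u_1,\theta_1)\in H\times L^2(\D)$.
\end{itemize}
There is $T_0>0$ such that, for every $T\in(0,T_0]$, there exist a control $\eta\in\Cc(\omega\times(0,T))$ and a number $\nu_0>0$ for which the solution to \eqref{eq:B} satisfies
\[
\|u(\cdot,T)-u_1\|+\|\theta(\cdot,T)-\theta_1\|<\varepsilon
\quad\mbox{for all }\ 0<\nu\leq\nu_0,\ \ \nu/P\leq\tau\leq P\nu.
\]
If the initial state or the target is zero, every $T>0$ is admissible.
\end{thrm}

\begin{thrm}\label{thm:NS}
Let $\omega\subset\D$ be nonempty and open, $\varepsilon>0$, $u_0\in\mathcal{V}$, and $u_1\in H$. For every sufficiently small $T>0$, and for every $T>0$ if $u_0=0$ or $u_1=0$, there exist $h\in\Cc(\omega\times(0,T))$ and $\nu_0>0$ such that the solution to
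\[
\pa_t u-\nu\Delta u+(u\cdot\nabla)u+\nabla p=he_2,\quad \nabla\cdot u=0,\quad u|_\Gamma=0,\quad u(\cdot,0)=u_0
\]
satisfies $\|u(\cdot,T)-u_1\|<\varepsilon$ for all $0<\nu\leq\nu_0$.
\end{thrm}

\begin{rmrk}
By the maximum principle, the temperature in Theorem~\ref{thm:main} is bounded independently of $\nu$ and $\tau$. The theorem can also be read at fixed $\nu,\tau>0$, as a statement on large states. For all large $R$, the control $R^3\eta(x,Rt)$ steers $(Ru_0,R^2\theta_0)$ in time $T/R$ to $(Ru_1,R^2\theta_1)$, with errors less than $\varepsilon R$ and $\varepsilon R^2$. The order $R^3$ is optimal for this time, because solutions issued from rest obey $\|u(\cdot,t)\|\leq t^2\sup_t\|\eta\|$.
\end{rmrk}

\begin{rmrk}
We state what is not proved. The initial states are arbitrarily large and form a dense set, but they vanish near $\Gamma$; general initial states would lead into the open part of the inviscid limit problem. Long control times between two nonzero states, non-analytic walls, and three-dimensional flows are not covered. Finally, $\nu_0$ depends on $\varepsilon$, so we make no claim about arbitrary accuracy at a fixed viscosity.
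\end{rmrk}

\section{Proof of the main result}

The proof has two ingredients. 1) The ideal fluid can be controlled by a vertical force and a heat source while it stays almost at rest near $\Gamma$; this is shown in Sections~\ref{sec:runge}--\ref{sec:vertical}. 2) Every ideal flow with this property is an inviscid limit of no-slip flows; this is Theorem~\ref{thm:limit} in Section~\ref{sec:limit}. The two are combined in Section~\ref{sec:conclusion}.

\subsection{Remarks on the viscous and ideal systems}\label{sec:remarks}

We write $v^\perp=(-v_2,v_1)$, $\nabla^\perp=(-\pa_2,\pa_1)$, and $\curl v=\pa_1v_2-\pa_2v_1$, and recall that
\begin{equation}\label{eq:lamb}
(v\cdot\nabla)v=(\curl v)v^\perp+\tfrac12\nabla|v|^2.
\end{equation}
The orthogonal projection $\Pi$ onto $H$ is bounded on each $H^m$ and preserves the curl. Every $v\in H$ equals $\nabla^\perp\psi$ for a single-valued $\psi$ that is constant on each component of $\Gamma$. Also $\int_\D v_1=0$, because $e_1=\nabla x_1$.

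Parametrize each component of $\Gamma$ by arclength $s\in\R/L\mathbb{Z}$, with $\D$ on the left. The holomorphic extension $\mathsf{c}(s+iz)$ of this parametrization defines conformal coordinates $(s,z)$ for $0\leq z<z_*$. The factor $\kappa=|\mathsf{c}'|^{-2}$ is real-analytic up to and across $z=0$, and $\kappa(s,0)=1$. We take $z_*$ so small that $1/2\leq\kappa\leq2$ and the charts of different components are disjoint. The collar $\Col_b$ is the union over all components of the sets $\{0\leq z<b\}$, and $\{z\geq b\}$ denotes its complement in $\D$.

It is convenient to allow an additional smooth force $f$ in the first equation of \eqref{eq:B}. For smooth forces and data in $\mathcal{V}\times\Cc$, there is a unique global solution, with
\[
u\in C([0,T];H^2)\cap L^2((0,T);H^3),\qquad \pa_tu\in L^2((0,T);H^1),
\]
and $(u,\theta)$ is smooth in $x$ on compact subsets of $\D$, up to $t=0$. This follows as for the planar Navier--Stokes equations \cite{Temam01,Temam82}. The maximum principle and the energy inequality bound $\sup|\theta|$, $\sup_t\|u\|$, and $\nu\int_0^T\|\nabla u\|^2\dd t$ independently of $\nu$ and $\tau$.

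The ideal system, with a coupling constant $\iota\in[0,1]$, reads
\begin{equation}\label{eq:ideal}
\pa_tu+\Pi\big((u\cdot\nabla)u\big)=\Pi(\iota\theta e_2+f),\quad \pa_t\theta+(u\cdot\nabla)\theta=\eta,\quad u(\cdot,t)\in H.
\end{equation}
Unless stated otherwise, $\iota=1$.

\begin{lmm}\label{lem:stab}
Let $f,\eta,u^a,\theta^a$ be smooth on $\overline{\D}\times[0,1]$, with $u^a(\cdot,t)\in H$ and $\sup_t\|(u^a,\theta^a)\|_4\leq M$. Suppose that $(u^a,\theta^a)$ solves \eqref{eq:ideal} up to an error of norm at most $\varrho$ in $C([0,1];H^3)$. If $\varrho$ is small in terms of $M$ only, then \eqref{eq:ideal} has a smooth solution on $[0,1]$ with the same initial value, and
\[
\sup_{t\in[0,1]}\big(\|(u-u^a,\theta-\theta^a)\|_3+\|\pa_t(u-u^a)\|_2\big)\leq C_M\varrho.
\]
\end{lmm}
\begin{proof}
Local existence of smooth solutions, and their continuation while the $H^3$ norm is bounded, follow as for the Euler equations \cite{Temam75}. The energy method used there rests on the bound $\|(1-\Pi)(v\cdot\nabla)v'\|_3\leq C\|v\|_3\|v'\|_3$ for $v,v'\in H\cap H^3$. We apply it to the difference of the two pairs, in whose equation the forces cancel. Its $H^3$ norm $X$ obeys $X'\leq C_M(X+X^2+\varrho)$ and $X(0)=0$, which gives the first bound. The second is read off from the equation.
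\end{proof}

\subsection{Potential flows that spare the walls}\label{sec:runge}

Fix an open square $Q=Q_1\times Q_2$ with $\overline{Q}\subset\omega$. Take $d>0$ so small that $20d<z_*$ and $\overline{Q}$ lies in the connected set $\D'=\D\setminus\overline{\Col}$, where $\Col=\Col_{20d}$. A \emph{tube} is a closed neighborhood $\{x:\operatorname{dist}(x,\Lambda)\leq\varrho\}$ of a segment $\Lambda$ which is an embedded disc, lies in $\D'$, and does not contain $Q$.

For $g\in\Cc(Q;\R^2)$ we have $\Pi g=g+\nabla p_g$, where $\Delta p_g=-\nabla\cdot g$ and $\pa_np_g|_\Gamma=0$. Since heating exerts no horizontal force, we must keep track of the two quantities
\begin{equation}\label{eq:IJ}
\begin{gathered}
I(g)=\int_\D g_1=-\int_\Gamma p_gn_1,\\
J(g)=I\big((\curl g)(\Pi g)^\perp\big)=-\frac12\int_\Gamma|\pa_sp_g|^2n_1.
\end{gathered}
\end{equation}
The boundary expressions follow from $\int_\D(\Pi g)_1=0$ and from \eqref{eq:lamb}. We write $J(g,g')$ for the symmetric bilinear form associated with $J$.

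Runge approximation was used by Glass and Horsin \cite{GH} to displace patches of fluid. The points here are that the flow is also small near the whole wall, and that $I$ and $J$ vanish.

\begin{thrm}\label{thm:runge}
There are $g_*,g_+,g_-\in\Cc(Q;\R^2)$ with $I(g_*)=1$, $I(g_\pm)=0$, and $J(g_\pm)=\pm1$. Moreover, for every tube $S$, vector $b\in\R^2$, and $\alpha>0$, there is $g\in\Cc(Q;\R^2)$ with
\[
I(g)=J(g)=0,\qquad |\Pi g-b|\leq\alpha\ \mbox{ on }S,\qquad |\Pi g|\leq\alpha\ \mbox{ on }\Col.
\]
\end{thrm}
\begin{proof}
\emph{Step 1. Approximation.} Let $S$ be a tube or the empty set, and $K=\overline{\Col}\cup S$. Let $h$ be smooth and harmonic near $K$ in $\overline{\D}$, with $\pa_nh|_\Gamma=0$. We claim that $h$ is a limit in $C^1(K)$ of functions $p_g+\mathrm{const}$ with $g\in\Cc(Q\setminus S;\R^2)$.

Take a slightly larger set $K'$ of the same form and a disc $B\subset Q\setminus K'$. Suppose that $\phi\in L^2(K')$ is orthogonal to the constants and to all $p_g$ with $g$ supported in $B$. Extend $\phi$ by zero and solve $\Delta v=\phi$, $\pa_nv|_\Gamma=0$. Then $0=\int\phi p_g=\int\nabla v\cdot g$, so $v$ is constant in $B$. Being harmonic in the connected set $\D\setminus K'$, it is constant there, say zero. Green's formula now gives $\int\phi h=0$. Thus $h$ can be approximated in $L^2(K')$, and by elliptic regularity in $C^1(K)$.

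\emph{Step 2. The fields $g_*$ and $g_\pm$.} The existence of $g_*$ is clear. Apply Step 1 to real combinations of the functions $\cosh(kz)e^{iks}$ on each collar. It shows that the traces $p_g|_\Gamma$ are dense in $C^1(\Gamma)$ modulo constants. The function $n_1$ takes both signs. Choose a nonzero $h_\pm\in C^\infty(\Gamma)$, supported in a short arc where $\mp n_1>0$, with $\int_\Gamma h_\pm n_1=0$. If $p_g|_\Gamma$ is close to $h_\pm$, then \eqref{eq:IJ} shows that $g-I(g)g_*$ has $I=0$ and $\pm J>0$. It remains to normalize.

\emph{Step 3. The field $g$.} Apply Step 1, with error $\alpha'$, to the function equal to $b\cdot x$ near $S$ and to $0$ near $\overline{\Col}$. By \eqref{eq:IJ}, the resulting $g$ has $I(g)=O(\alpha')$. Replace it by $g-I(g)g_*$. Then $I(g)=0$, $J(g)=O(\alpha'^2)$, and $J(g,g_\pm)=O(\alpha')$. Choose the sign so that $\pm J(g)\leq0$. The polynomial
\[
J(g+\lambda g_\pm)=J(g)+2\lambda J(g,g_\pm)\pm\lambda^2
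\]
then has a real root $\lambda=O(\alpha')$. The field $g+\lambda g_\pm$ has all the required properties if $\alpha'$ is small.
\end{proof}

\subsection{Steering the ideal fluid}\label{sec:ideal}

We first allow a force in $Q$ whose horizontal resultant vanishes. The argument is a version of Coron's return method \cite{CoronE,CoronNS}. As in \cite{NR,R1}, the pieces of a partition of unity visit the control zone one after the other.

\begin{thrm}\label{thm:ideal}
Let $u_0,u_1\in\mathcal{V}$ and $\theta_0,\theta_1\in\Cc(\D)$ be supported in $\D'$, and let $a,\varepsilon>0$. For every sufficiently small $\delta>0$ there are smooth $f$ and $\eta$, compactly supported in $Q\times(0,1)$ and with $I(f(\cdot,t))=0$ for all $t$, such that the solution to \eqref{eq:ideal} issued from $(\delta u_0,\delta^2\theta_0)$ is smooth on $[0,1]$ and satisfies
\begin{gather}
\|\delta^{-1}u(\cdot,1)-u_1\|_3+\|\delta^{-2}\theta(\cdot,1)-\theta_1\|_3<\varepsilon,\label{eq:goal}\\
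\sup_{\Col\times[0,1]}\big(|u|+|\pa_tu|\big)<a.\label{eq:quiet}
\end{gather}
If $\theta_0=\theta_1=0$, then $\theta\equiv0$.
\end{thrm}
\begin{proof}
\emph{Step 1. Reference flow.} Let $K_0\subset\D'$ be a compact set containing the four supports. Join each $x\in K_0$ to the center of $Q$ by a polygonal path in $\D'$ with short segments. Choose $\varrho_x>0$ so that the closed $2\varrho_x$-neighborhoods of these segments are tubes, and that of the center lies in $Q$. Finitely many discs $B_j=B(x_j,\varrho_{x_j})$ cover $K_0$. Let $b_{j,1},\dots,b_{j,n_j}$ be the displacement vectors along the $j$-th path. Let $g_{j,l}$ be given by Theorem~\ref{thm:runge} for $b_{j,l}$ and the corresponding tube, with an accuracy $\alpha$ to be fixed.

Choose disjoint closed subintervals of $(0,1/2)$, ordered as follows: for $j=1,2,\dots$ in turn, there are $n_j$ outbound intervals, one pause, and $n_j$ return intervals. Each carries a nonnegative bump function $\beta_0$ of integral one. Set $\bar g=\beta_0g_{j,l}$ on the $l$-th outbound interval. On the return intervals, set $\bar g=-\beta_0g_{j,l}$ with $l$ in reverse order. Elsewhere, set $\bar g=0$. Let $\bar y=\Pi\bar g$, and denote its flow by $\mathcal{Y}_t$.

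The intervals and bump functions do not depend on $\alpha$. We may thus fix $\alpha$ so small that $n_j\alpha<\varrho_{x_j}$ for all $j$, and
\begin{equation}\label{eq:ybar}
|\bar y|+|\pa_t\bar y|\leq a/2\quad\mbox{in }\Col\times[0,1].
\end{equation}
The return intervals undo the outbound ones exactly. Hence $\mathcal{Y}_t$ is the identity after each round trip, and in particular for $t\geq1/2$. On its way out, $B_j$ stays in its tubes, so $\mathcal{Y}_t(B_j)\subset Q$ during the $j$-th pause. Also $I(\bar g)=J(\bar g)=0$ at all times.

\emph{Step 2. Linear problem.} Write $u_1-u_0=\sum m_j$ and $\theta_1-\theta_0=\sum\vartheta_j$, with smooth terms compactly supported in $B_j$. Let $\rho_j(t)$ pass smoothly from $0$ to $1$ within the $j$-th pause. Define $m$ and $\vartheta$ by
\[
(D\mathcal{Y}_t)^\top m(\mathcal{Y}_t,t)=u_0+\sum\rho_j(t)m_j,\qquad
\vartheta(\mathcal{Y}_t,t)=\theta_0+\sum\rho_j(t)\vartheta_j.
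\]
Differentiating in time gives
\[
\pa_tm+(\curl m)\bar y^\perp+\nabla(m\cdot\bar y)=f^\flat,\qquad \pa_t\vartheta+(\bar y\cdot\nabla)\vartheta=\eta^\flat,
\]
with $f^\flat$ and $\eta^\flat$ compactly supported in $Q\times(0,1/2)$. Thus $v=\Pi m$ solves $\pa_tv+\Pi((\curl v)\bar y^\perp)=\Pi f^\flat$. The pair $(v,\vartheta)$ equals $(u_0,\theta_0)$ at $t=0$ and $(u_1,\theta_1)$ for $t\geq1/2$.

\emph{Step 3. Ansatz.} For $\beta\in\Cc((1/2,1))$, a function $\lambda(t)$, and a sign, all to be chosen, set
\begin{gather*}
g^\delta=\bar g+\sqrt\delta\,\beta g_\pm+\delta\lambda g_*,\qquad u^a=\Pi g^\delta+\delta v,\\
f^\delta=\delta f^\flat+\pa_tg^\delta+(\curl g^\delta)(u^a)^\perp.
\end{gather*}
Below, $O(\cdot)$ refers to any $C^m$ norm in $(x,t)$, as $\delta\to0$. By \eqref{eq:lamb},
\[
\pa_tu^a+\Pi\big((u^a\cdot\nabla)u^a\big)-\Pi f^\delta=\delta\,\Pi\big((\curl v)(u^a-\bar y)^\perp\big)=O(\delta^{3/2}).
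\]
Since $\bar g$ and $\beta$ have disjoint supports in time,
\[
I(f^\delta)=\delta\Big(\lambda'+2J(\bar g,g_*)\lambda+I\big(f^\flat+(\curl\bar g)v^\perp\big)\pm\beta^2\Big)+O(\delta^{3/2}).
\]
Let $\lambda$ solve the linear equation that makes the bracket vanish, with $\lambda(0)=0$. On $[1/2,1]$ this equation reads $\lambda'=\mp\beta^2$. We choose the sign and $\beta$ so that $\pm\int\beta^2=\lambda(1/2)$. Then $\lambda$ vanishes near $0$ and near $1$. Consequently $f=f^\delta-I(f^\delta)g_*$ is compactly supported in $Q\times(0,1)$, satisfies $I(f)=0$, and differs from $f^\delta$ by $O(\delta^{3/2})$.

\emph{Step 4. Exact solution.} The pair $(u^a,\delta\vartheta)$ solves \eqref{eq:ideal}, with $\iota=\delta$ and forces $(f,\delta\eta^\flat)$, up to $O(\delta^{3/2})$. It is bounded in $H^4$ uniformly in $\delta$. Lemma~\ref{lem:stab} gives an exact solution $(u,\widetilde\theta)$ within $C\delta^{3/2}$ of it. Then $(u,\delta\widetilde\theta)$ solves \eqref{eq:ideal} with $\iota=1$ and forces $(f,\delta^2\eta^\flat)$. The left-hand side of \eqref{eq:goal} is at most $C\sqrt\delta$. Finally, \eqref{eq:quiet} follows from \eqref{eq:ybar} and $u^a=\bar y+O(\sqrt\delta)$.
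\end{proof}

\subsection{Removing the horizontal force}\label{sec:vertical}

We now replace the horizontal force by the Reynolds stress of a fast oscillation, in the spirit of Agrachev and Sarychev \cite{AS}. The oscillation and its corrector are both supported in $Q$, so that \eqref{eq:quiet} survives.

\begin{thrm}\label{thm:vertical}
Theorem~\ref{thm:ideal} remains true with a force of the form $f=he_2$, where $h\in\Cc(Q\times(0,1))$.
\end{thrm}
\begin{proof}
Let $u,\theta,f,\eta$ be given by Theorem~\ref{thm:ideal}, and write $[F]=\int_{Q_1}F\dd x_1$. If $F\in\Cc(Q\times(0,1);\R^2)$ has $[F_1]=0$, then $q=\int^{x_1}F_1$ is compactly supported and
\begin{equation}\label{eq:vert}
\Pi F=\Pi(he_2),\qquad h=F_2-\pa_2q\in\Cc(Q\times(0,1)).
\end{equation}
Because $I(f)=0$, we have $[f_1]=\pa_2\Sigma$ with $\Sigma\in\Cc(Q_2\times(0,1))$. Take $b\in\Cc(Q_2\times(0,1))$ equal to $1$ on the support of $\Sigma$. Take $\alpha_0,\alpha_1,\alpha_2\in\Cc(Q_1)$ with $[\alpha_0]=1$, $[\alpha_1]=[\alpha_2]=0$, and $[\alpha_1'\alpha_2]=2$; for instance, $\alpha_2$ may be a multiple of $\alpha_1'$. The function
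\[
\Phi=b(x_2,t)\Big(\alpha_1(x_1)+\alpha_2(x_1)\int^{x_2}\Sigma\Big)\in\Cc(Q\times(0,1))
\]
satisfies $[\Phi]=0$ and $[\pa_1\Phi\,\pa_2\Phi]=2b^2\Sigma=2\Sigma$. With $\Theta=[u\cdot e_1\,\pa_1\Phi-u\cdot e_2\,\pa_2\Phi]$ and a large $N$, define
\[
\phi=\Phi\cos(Nt)+\frac{\alpha_0}{N}\Big(\Theta\sin(Nt)-\frac{\Sigma}{2}\sin(2Nt)\Big),\qquad \zeta=\nabla^\perp\phi.
\]
The pair $(u+\zeta,\theta)$ solves \eqref{eq:ideal} with heat source $\eta+(\zeta\cdot\nabla)\theta$ and force
\[
F=f+\pa_t\zeta+\nabla\cdot(\zeta\otimes\zeta+\zeta\otimes u+u\otimes\zeta).
\]
Both are compactly supported in $Q\times(0,1)$. In every spatial $C^m$ norm, uniformly in time,
\[
[F_1]=\pa_2\big(\Sigma-\pa_t[\phi]-2\Sigma\cos^2(Nt)+\Theta\cos(Nt)\big)+O(1/N)=O(1/N),
\]
since $\pa_t[\phi]=\Theta\cos(Nt)-\Sigma\cos(2Nt)+O(1/N)$. Apply \eqref{eq:vert} to $F-\alpha_0[F_1]e_1$. It shows that $(u+\zeta,\theta)$ solves the system with a force $he_2$, up to an error $O(1/N)$. This pair is bounded in $H^4$ uniformly in $N$, and $\zeta$ vanishes in $\Col$ and at $t=0,1$. For large $N$, Lemma~\ref{lem:stab} gives an exact solution that still satisfies the strict inequalities \eqref{eq:goal} and \eqref{eq:quiet}. If $\theta\equiv0$, the new temperature vanishes as well.
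\end{proof}

\subsection{The inviscid limit}\label{sec:limit}

In the next theorem the threshold $a$ does not depend on the size of the flow outside the collar. This is essential, because the fields of Theorem~\ref{thm:runge} become huge as $\alpha\to0$.

The separation of wall vorticity from bulk vorticity follows Maekawa \cite{Maekawa}. The pairing of a velocity estimate with a weighted vorticity estimate is related to \cite{WWZ,FTZ}. The solution-dependent radius of analyticity is due to Chemin \cite{Chemin}, and was used for boundary layers in \cite{ZZ,CMSZ}. We truncate the analytic weight at frequency $1/\nu$, so that exponentially small errors need not be analytic.

\begin{thrm}\label{thm:limit}
There is $d_*>0$, depending only on $\D$, such that for all $d\in(0,d_*]$ and $P\geq1$ there exists $a>0$ with the following property. Let $(\bar u,\bar\theta)$ be a smooth solution to \eqref{eq:ideal} on $[0,1]$, with smooth forces $(f,\eta)$. Assume that $\bar u(\cdot,0)$, $\bar\theta(\cdot,0)$, $f$, and $\eta$ vanish in $\Col_{20d}$, and that
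\[
|\bar u|+|\pa_t\bar u|\leq a\quad\mbox{in }\Col_{20d}\times[0,1].
\]
Then there are $C,\nu_0>0$ such that, for $0<\nu\leq\nu_0$ and $\nu/P\leq\tau\leq P\nu$, the solution to \eqref{eq:B} with the same initial values and forces obeys
\begin{equation}\label{eq:limit}
\sup_{t\in[0,1]}\big(\|u-\bar u\|+\|\theta-\bar\theta\|\big)\leq C\nu^{1/4}.
\end{equation}
\end{thrm}
\begin{proof}
The constants $c,c_i$, and those implicit in $\lesssim$, depend only on $\D,d,P$. The number $a$ will be small in terms of these. The constants $C$ may also depend on the ideal solution and the forces, and $\nu$ will be small in terms of all of them. Set $w=\curl u$, $\bar w=\curl\bar u$, and $e=u-\bar u$.

If $2a<d$, an ideal particle that meets $\Col_{11d}$ stays in $\Col_{20d}$ throughout $[0,1]$. Hence $\bar\theta$, and then $\bar w$, vanish in $\Col_{10d}$. By Kelvin's theorem, $\bar u$ has zero circulation along each component of $\Gamma$.

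\paragraph{Step 1. Bootstrap assumptions.}
Let $\chi(z)$ be a cutoff equal to $1$ for $z\leq6d$ and to $0$ for $z\geq7d$. Near a component of $\Gamma$, a subscript $k\in(2\pi/L)\mathbb{Z}$ denotes a Fourier coefficient in $s$, and $\langle k\rangle=(1+k^2)^{1/2}$. For $v\in H$ with stream function $\psi$, normalized to vanish on that component, set
\[
(\mathcal{L}v)_k=-\int_0^\infty\chi'(z)e^{-|k|z}(\pa_z+|k|)\psi_k(z)\dd z.
\]
This expression involves only $\nabla\psi$ on the support of $\chi'$. Thus
\begin{equation}\label{eq:test}
(\mathcal{L}v)_k=\int_\D v\cdot\varphi_k,\qquad \|\varphi_k\|_3\lesssim\langle k\rangle^3e^{-6d|k|},
\end{equation}
with $\varphi_k$ supported in $\{6d\leq z\leq7d\}$. Put $\|U\|_*^2=\sum e^{10d|k|}|U_k|^2$, summed over all components. Then $\|\mathcal{L}v\|_*\lesssim\|v\|_{L^2(\Col_{7d})}$.

Let $T_*\in(0,1]$ be maximal such that
\begin{equation}\label{eq:boot}
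|e|\leq a\ \mbox{ on }\{z\geq d\}\times[0,T_*],\qquad \int_0^{T_*}\|\pa_t\mathcal{L}e\|_*^2\dd t\leq a^2.
\end{equation}
All estimates below are on $[0,T_*]$, with constants independent of $T_*$. The function $U=\mathcal{L}u$, which will be the slip velocity seen by the boundary layer, vanishes at $t=0$. Therefore
\begin{equation}\label{eq:U}
\sup_t\|U\|_*^2+\int_0^{T_*}\|\pa_tU\|_*^2\dd t\lesssim a^2.
\end{equation}

\paragraph{Step 2. A barrier between the wall and the bulk.}
On $\{d\leq z\leq10d\}$ we have $|u|\leq2a$ and $|\theta|\leq C$, and the forces and initial data vanish. Dilating space and time by the factor $1/\nu$ gives a system with unit viscosity, diffusivity in $[1/P,P]$, and bounded velocity and temperature. Serrin's interior regularity argument \cite{Serrin}, that is, the heat equation bootstrap for $w$ and $\theta$, applies on unit cylinders. It applies up to $t=0$ after extension by zero to negative times. Hence, on $\{3d/2\leq z\leq9d\}$, each spatial derivative of $(u,\theta)$ is bounded by $C$ times a power of $1/\nu$.

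Consider a substrip of this region and a function $g$ on it such that
\[
|g|\leq M,\qquad g(\cdot,0)=0,\qquad |\pa_tg+u\cdot\nabla g-\nu'\Delta g|\leq M',
\]
where $\nu'\in\{\nu,\tau\}$. Let $\varsigma(z)\in[0,1]$ be smooth, vanish at both edges, and equal $1$ on a slightly smaller strip. The function $\Xi=\exp(\lambda(t/2-\varsigma)/\nu)$ satisfies
\[
(\pa_t+u\cdot\nabla-\nu'\Delta)\Xi=\frac\lambda\nu\Big(\frac12-u\cdot\nabla\varsigma+\nu'\Delta\varsigma-\frac{\nu'}{\nu}\lambda|\nabla\varsigma|^2\Big)\Xi\geq0,
\]
provided that $\lambda$, $a$, and $\nu$ are small in terms of $\D,d,P$. Comparison with $M\Xi+M't$ gives $|g|\leq Me^{-\lambda/(2\nu)}+M'$ on the smaller strip.

Apply this to $\theta$, with $M'=0$, and interpolate with the polynomial bounds on higher derivatives. Then apply it to $w$, with $M'=\sup|\pa_1\theta|$, and interpolate again. We obtain $c>0$ such that
\begin{equation}\label{eq:barrier}
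\|w\|_{C^4}+\|\theta\|_{C^4}\leq Ce^{-c/\nu}\quad\mbox{on }\{2d\leq z\leq8d\}.
\end{equation}
Next, test the temperature equation with $\widetilde\chi^2\theta$, where $\widetilde\chi(z)$ passes from $1$ to $0$ on $[7d,8d]$. The commutator terms are controlled by \eqref{eq:barrier}. After decreasing $c$, this gives
\begin{equation}\label{eq:cold}
\sup_t\|\theta\|_{L^2(\Col_{7d})}+\|\nabla\theta\|_{L^2(\Col_{7d}\times(0,T_*))}\leq Ce^{-c/\nu}.
\end{equation}

\paragraph{Step 3. The wall problem.}
In Steps 3 and 4 we work near one component, and $\nabla$, $\Delta$ refer to the variables $(s,z)$. Let $\psi$ be the stream function of $u$, so that $\psi=\pa_z\psi=0$ at $z=0$. With $\varpi=\Delta\psi=w/\kappa$ and $\{\psi,g\}=\pa_s\psi\,\pa_zg-\pa_z\psi\,\pa_sg$, the vorticity equation reads
\[
\pa_t\varpi+\{\psi,\kappa\varpi\}-\nu\Delta(\kappa\varpi)=\kappa^{-1}\pa_1\theta.
\]
Set $\varpi^b=\chi\varpi$. On the half-cylinder $z>0$, let $\psi^b$ solve $\Delta\psi^b=\varpi^b$, with $\psi^b|_{z=0}=0$ and $\nabla\psi^b\in L^2$. Explicitly,
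\begin{equation}\label{eq:green}
\psi^b_k(z)=-\int_0^\infty\frac{e^{-|k||z-z'|}-e^{-|k|(z+z')}}{2|k|}\,\varpi^b_k(z')\dd z',
\end{equation}
with the kernel $\min(z,z')$ if $k=0$. The kernel lies between $0$ and $z'$, and its $z$-derivative is bounded by $1$. By the no-slip condition,
\[
-\pa_z\psi^b_k(0)=\int_0^\infty e^{-|k|z}\varpi^b_k\dd z=\int_0^\infty\chi\,\pa_z\big(e^{-|k|z}(\pa_z+|k|)\psi_k\big)\dd z=U_k.
\]
Thus $\psi-\psi^b$ is harmonic for $z<6d$, with Cauchy data $(0,U)$ at $z=0$. Let $\chi_1(z)$ pass from $1$ to $0$ on $[2d,3d]$, and put
\[
\psi^e=\chi_1(z)\sum_kU_k\frac{\sinh(kz)}{k}e^{iks},
\]
where the quotient means $z$ for $k=0$. Then $\psi=\psi^b+\psi^e$ for $z\leq2d$, and
\begin{equation}\label{eq:wall}
\pa_t\varpi^b+\{\psi^b+\psi^e,\kappa\varpi^b\}-\nu\Delta(\kappa\varpi^b)=F,
\end{equation}
where
\[
F=\chi\kappa^{-1}\pa_1\theta+\{\psi^b+\psi^e,\chi w\}-\chi\{\psi,w\}-\nu[\Delta,\chi]w.
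\]
The sum of the last three terms is supported in $\{2d\leq z\leq7d\}$. Moreover, $\|\nabla\psi^b\|_{L^2}\lesssim\|w\|$, which is at most $C\nu^{-1/2}$ in $L^2(0,T_*)$. So \eqref{eq:barrier} and \eqref{eq:cold} give, after decreasing $c$ once more,
\begin{equation}\label{eq:F}
\|F\|_{L^2_{s,z,t}}\leq Ce^{-c/\nu}.
\end{equation}

Introduce $\ell=\sqrt\nu$, $Z=z/\ell$, $\nabla_\ell=(\ell\pa_s,\pa_Z)$, and $\Delta_\ell=\nabla_\ell\cdot\nabla_\ell$. Rescale by
\[
\phi^b=\psi^b/\ell,\qquad \phi^e=\psi^e/\ell,\qquad W=\ell\varpi^b=\Delta_\ell\phi^b.
\]
Fix $\xi\in\Cc([0,1))$ with $\xi(0)=0$ and $\xi'(0)=1$, and set
\[
\phi=\phi^b+U\xi(Z),\qquad V=\Delta_\ell\phi,\qquad W^c=W-V=-\Delta_\ell(U\xi).
\]
Then $\phi=\pa_Z\phi=0$ at $Z=0$. The function $V$ is supported in $\{Z\leq7d/\ell\}$ and vanishes at $t=0$. Equation \eqref{eq:wall} becomes
\begin{equation}\label{eq:V}
\pa_tV-\Delta_\ell(\kappa V)=\mathcal{R}:=N_1+N_2+N_3+\ell F,
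\end{equation}
where
\begin{gather*}
N_1=\pa_Z(\phi^b+\phi^e)\,\pa_s(\kappa W)-\pa_s\phi^b\,\pa_Z(\kappa W),\\
N_2=-\pa_s\phi^e\,\pa_Z(\kappa W),\qquad N_3=\Delta_\ell(\kappa W^c)-\pa_tW^c.
\end{gather*}

\paragraph{Step 4. Estimates at the wall.}
Fix $\gamma\in(0,10^{-3}]$ and $\sigma_0\in(0,d]$ with $98\gamma d^2+\sigma_0\leq c/2$. Let
\[
G=e^{\gamma(2-t)Z^2},\qquad \rho=ZG,\qquad \mu_k=\min(|k|,1/\nu).
\]
For a nonincreasing radius $\sigma(t)\in[0,\sigma_0]$, chosen below, define
\[
|g|_j^2=\sum_k\langle k\rangle^{2j}e^{2\sigma\mu_k}\|g_k\|_{L^2_Z}^2.
\]
Define $|g|_{j,\infty}$ in the same way with $L^\infty_Z$, and let $\langle\cdot,\cdot\rangle$ be the real scalar product of $|\cdot|_1$. The weight $\mu$ is subadditive, and $H^1$ multiplies $H^{1/2}$ and $H^1$ on the circle. Therefore
\begin{equation}\label{eq:prod}
|gg'|_j\leq C_L\min\big(|g|_j|g'|_{1,\infty},\ |g|_{j,\infty}|g'|_1\big),\qquad j\in\{1/2,1\},
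\end{equation}
with $C_L$ depending only on $L$. The factor $\kappa$ only multiplies functions supported in $\{z\leq7d\}$, so we take its norms on this set. By analyticity and $\kappa(s,0)=1$, we can fix $d_*=d_*(\D)<z_*/20$ so that
\[
C_L|\kappa-1|_{1,\infty}\leq1/8,\qquad |\kappa|_{2,\infty}\lesssim1,\qquad |\nabla_\ell\kappa|_{1,\infty}\lesssim\ell.
\]
The computations below are justified by the regularity stated in Section~\ref{sec:remarks}, since $e^{\sigma\mu_k}$ is bounded for fixed $\nu$.

\emph{Linear part.} We first pair \eqref{eq:V} with $\rho^2V$. There is no boundary term, as $\rho$ vanishes at $Z=0$. By \eqref{eq:prod} and Young's inequality,
\[
\langle\nabla_\ell(\kappa V),\nabla_\ell(\rho^2V)\rangle\geq\tfrac12|\rho\nabla_\ell V|_1^2-6|V\pa_Z\rho|_1^2-c_0\ell^2|\rho V|_1^2.
\]
We have $0\leq\pa_Z\rho\leq G+4\gamma Z\rho$, $192\gamma^2\leq\gamma/4$, and $\pa_t\rho=-\gamma Z^2\rho$. In addition, for any $Z_0>0$,
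\[
|GV|_1^2\leq e^{4\gamma Z_0^2}|V|_1^2+Z_0^{-4}|Z\rho V|_1^2,\qquad |\rho V|_1^2\leq|GV|_1^2+|Z\rho V|_1^2.
\]
Taking $Z_0$ large, we find $A=A(\gamma)>0$ such that, for small $\nu$,
\[
\frac12\frac{\mathrm{d}}{\mathrm{d}t}|\rho V|_1^2-\sigma'|\mu^{1/2}\rho V|_1^2+\frac12|\rho\nabla_\ell V|_1^2+\frac\gamma2|Z\rho V|_1^2\leq A|V|_1^2+\langle\mathcal{R},\rho^2V\rangle.
\]
Next we pair \eqref{eq:V} with $-\phi$. Since $\phi$ vanishes to second order at $Z=0$, the viscous term gives $\langle\kappa V,V\rangle\geq\frac12|V|_1^2$. As $\sigma'\leq0$,
\[
\frac12\frac{\mathrm{d}}{\mathrm{d}t}|\nabla_\ell\phi|_1^2+\frac12|V|_1^2\leq-\langle\mathcal{R},\phi\rangle.
\]
Put
\begin{gather*}
E=|\rho V|_1^2+4A|\nabla_\ell\phi|_1^2,\qquad \mathcal{T}=\rho^2V-4A\phi,\\
D=|\rho\nabla_\ell V|_1^2+|Z\rho V|_1^2+|GV|_1^2.
\end{gather*}
Adding $4A$ times the second inequality to the first, we get
\begin{equation}\label{eq:lin}
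\tfrac12E'-\sigma'|\mu^{1/2}\rho V|_1^2+c_1D\leq\langle\mathcal{R},\mathcal{T}\rangle.
\end{equation}
From $\|\nabla_\ell\phi_k\|^2_{L^2}=-\int V_k\overline{\phi_k}\dd Z$ and Hardy's inequality, we have $\|\phi_k/Z\|_{L^2}\leq4\|ZV_k\|_{L^2}$. Hence
\begin{equation}\label{eq:T}
|\mathcal{T}/\rho|_j\lesssim|\rho V|_j,\qquad
|\rho V|_1+\ell|\rho V|_2+|Z\mathcal{T}/\rho|_1\lesssim D^{1/2}.
\end{equation}

\emph{Right-hand side.} Let $X=|\rho V|_{3/2}+\|U\|_*$ and $Y=D^{1/2}+\|U\|_*$. The bounds on the kernel in \eqref{eq:green} give
\[
\|\pa_Z\phi^b_k\|_{L^\infty}\leq\|W_k\|_{L^1}\lesssim\|GW_k\|_{L^2},\qquad
\|\phi^b_k\|_{L^\infty}\leq\|ZW_k\|_{L^1}\lesssim\|\rho W_k\|_{L^2}.
\]
Also $|\pa_Z\phi^e_k|+|\phi^e_k|/Z\lesssim e^{3d|k|}|U_k|$, and $\sigma\leq d$. It follows that
\begin{gather*}
|\pa_Z(\phi^b+\phi^e)|_{1,\infty}+|\rho\,\pa_Z(\kappa W)|_1\lesssim Y,\\
|\pa_s\phi^b|_{1/2,\infty}+|\rho\,\pa_s(\kappa W)|_{1/2}\lesssim X,\qquad
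|Z^{-1}\pa_s\phi^e|_{1,\infty}\lesssim\|U\|_*.
\end{gather*}
Using \eqref{eq:prod} and \eqref{eq:T}, we obtain
\begin{align*}
|\langle N_1,\mathcal{T}\rangle|&\leq|\rho N_1|_{1/2}\,|\mathcal{T}/\rho|_{3/2}\lesssim X^2Y,\\
|\langle N_2,\mathcal{T}\rangle|&\leq|\rho N_2/Z|_1\,|Z\mathcal{T}/\rho|_1\lesssim\|U\|_*Y^2,\\
|\langle N_3,\mathcal{T}\rangle|&\leq|\rho N_3|_1\,|\mathcal{T}/\rho|_1\lesssim(\|U\|_*+\|\pa_tU\|_*)D^{1/2},\\
|\langle\ell F,\mathcal{T}\rangle|&\leq\ell\,|\rho F|_0\,|\mathcal{T}/\rho|_2\lesssim|\rho F|_0\,D^{1/2}.
\end{align*}
On the support of $F$ we have $Ge^{\sigma\mu_k}\leq e^{c/(2\nu)}$, by the choice of $\gamma$ and $\sigma_0$. So \eqref{eq:F} and \eqref{eq:U} show that $\mathfrak{f}=\|U\|_*+\|\pa_tU\|_*+|\rho F|_0$ satisfies $\int\mathfrak{f}^2\dd t\lesssim a^2$ for small $\nu$. Altogether,
\[
\langle\mathcal{R},\mathcal{T}\rangle\leq c_2\big(Y|\rho V|_{3/2}^2+aY^2+\mathfrak{f}D^{1/2}\big).
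\]

\emph{Choice of the radius.} Distinguishing $|k|\leq1/\nu$ from $|k|>1/\nu$, we see that
\[
c_2Y|k|\leq c_3(Y+Y^2)\mu_k+\tfrac12c_1\nu k^2.
\]
Define $\sigma$ by $\sigma'=-c_3(Y+Y^2)$ and $\sigma(0)=\sigma_0$. For fixed $\nu$, the right-hand side is Lipschitz in $\sigma\in[0,\sigma_0]$ with a constant that is integrable in time. Thus $\sigma$ exists as long as it stays positive. Since $\langle k\rangle\leq1+|k|$ and $\ell^2|\rho\,\pa_sV|_1^2\leq D$, inequality \eqref{eq:lin} yields
\[
E'+c_1D\lesssim(E^{1/2}+a)Y^2+\mathfrak{f}D^{1/2},\qquad E(0)=0.
\]
Let $a$ be small. As long as $E\leq a$ and $\sigma>0$, we deduce that $E+\int_0^tD\lesssim a^2$, and then that $\sigma_0-\sigma\lesssim a$. By continuity, these bounds hold on all of $[0,T_*]$. Write $\|\cdot\|_{\tan}$ for the norm of $L^2_zH^1_s$. Undoing the scaling, we have proved
\begin{equation}\label{eq:layer}
\sup_t\|z\varpi^b\|_{\tan}\lesssim\nu^{1/4},\qquad \int_0^{T_*}\|\varpi^b\|_{\tan}^2\dd t\lesssim\nu^{-1/2}.
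\end{equation}

\paragraph{Step 5. Estimates in the bulk.}
Regard $\chi$ as a function on $\D$. The remainders
\[
q=(1-\chi)w-\bar w,\qquad r=(1-\chi)\theta-\bar\theta
\]
are supported in $\{z\geq6d\}$, and $\curl e=q+\chi w$.

Let $\chi^j$ be the part of $\chi$ near the component $\Gamma_j$. By the no-slip condition, $\int\chi^jw=-\int u\cdot\nabla^\perp\chi^j$. Test the momentum equation with $\nabla^\perp\chi^j\in\mathcal{V}$, and use \eqref{eq:lamb}, $\Delta u=\nabla^\perp w$, and \eqref{eq:barrier}. This gives $|\int\chi^jw|\leq Ce^{-c/\nu}$.

Write $e=\nabla^\perp\Psi$ with $\int_\D\Psi=0$, and let $\Psi_j$ be the value of $\Psi$ on $\Gamma_j$. Then $\|\Psi\|_1+\sum|\Psi_j|\lesssim\|e\|$. As $e$ has zero circulation along each $\Gamma_j$,
\[
\|e\|^2=-\int\Psi q-\sum_j\int(\Psi-\Psi_j)\chi^jw-\sum_j\Psi_j\int\chi^jw.
\]
Hardy's inequality and \eqref{eq:layer} now give $\|e\|\leq C(\|q\|+\nu^{1/4})$. By interior elliptic regularity and \eqref{eq:barrier},
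\begin{equation}\label{eq:e}
\|e\|+\|e\|_{H^3(\{z>5d\})}\leq C(\|q\|_2+\nu^{1/4}).
\end{equation}
The remainders vanish at $t=0$ and solve
\begin{align*}
\pa_tq+u\cdot\nabla q-\nu\Delta q&=-e\cdot\nabla\bar w+\pa_1r+\nu\Delta\bar w+\mathcal{E}_1,\\
\pa_tr+u\cdot\nabla r-\tau\Delta r&=-e\cdot\nabla\bar\theta+\tau\Delta\bar\theta+\mathcal{E}_2.
\end{align*}
Here $\mathcal{E}_1$ and $\mathcal{E}_2$ collect the terms with derivatives of $\chi$. By Step 2, they are exponentially small in $H^2$ and $H^3$, respectively. There are no boundary terms. Thus the usual commutator estimates and \eqref{eq:e} show that $\mathcal{X}=\|q\|_2+\|r\|_3$ obeys $\mathcal{X}'\leq C(\mathcal{X}+\mathcal{X}^2+\nu^{1/4})$. Hence $\mathcal{X}\leq C\nu^{1/4}$ for small $\nu$. Together with \eqref{eq:cold} and \eqref{eq:e}, this proves \eqref{eq:limit} on $[0,T_*]$.

On $\{d/2<z<6d\}$ we have $\Delta_{s,z}\Psi=\varpi^b$, which is at most $C\nu^{1/4}$ in $L^2_zH^1_s$ by \eqref{eq:layer}. Interior $H^2$ estimates for $\Psi$ and $\pa_s\Psi$ bound $e$ by $C\nu^{1/4}$ in $H^1_zH^1_s\subset L^\infty$ on $\{d\leq z\leq5d\}$. With \eqref{eq:e}, we get
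\begin{equation}\label{eq:imp1}
\|e\|_{L^\infty(\{z\geq d\})}+\|e\|_{H^1(\{z>d\})}\leq C\nu^{1/4}.
\end{equation}

\paragraph{Step 6. The wall drag.}
It remains to improve the second bound in \eqref{eq:boot}. For $z\leq2d$ we have $\psi=\psi^b+\psi^e$. Moreover, $\|\nabla\psi^b\|_{\tan}\lesssim\|z\varpi^b\|_{\tan}$ and $\|\nabla^2\psi^b\|_{\tan}\lesssim\|\varpi^b\|_{\tan}$. On this region, put $A_1=\|\nabla\psi\|_{\tan}$ and $A_2=A_1+\|\nabla^2\psi\|_{\tan}$. By \eqref{eq:layer},
\[
\sup_tA_1\leq C,\qquad \|A_2\|_{L^2(0,T_*)}\leq C\nu^{-1/4}.
\]
There we also have
\begin{gather*}
|(u\cdot\nabla)u|\lesssim|\nabla\psi|\big(|\nabla\psi|+|\pa_s\nabla\psi|\big)+|\pa_s\psi||\nabla^2\psi|,\\
\|\nabla\psi\|_{L^\infty}+\|\nabla^2\psi\|_{L^\infty_sL^2_z}\lesssim A_2,\qquad \|\pa_s\psi\|_{L^2_sL^\infty_z}\lesssim A_1.
\end{gather*}
So $(u\cdot\nabla)u$ is bounded in $L^2(\Col_{2d})$ by a multiple of $A_1A_2$. With \eqref{eq:imp1}, both $\nabla u$ and $(u\cdot\nabla)u$ are at most $C\nu^{-1/4}$ in $L^2(\D\times(0,T_*))$. Testing the momentum equation with $-\nu\Pi\Delta u$ and using Stokes regularity gives $\nu\|u\|_{L^2_tH^2}\leq C\nu^{-1/4}$. The trace inequality $\|w\|_{L^2(\Gamma)}^2\lesssim\|u\|_1\|u\|_2$ then yields
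\[
\nu\|w\|_{L^2(\Gamma\times(0,T_*))}\leq C\nu^{1/4}.
\]
Now test the difference of the two momentum equations with $\Pi\varphi_k$, where $\varphi_k$ is from \eqref{eq:test}. Integrating by parts in the convective terms and in $\nu\Delta u=\nu\nabla^\perp w$, we find
\[
|\pa_t(\mathcal{L}e)_k|\leq C\big(\|e\|+\|\theta-\bar\theta\|+\nu\|w\|+\nu\|w\|_{L^2(\Gamma)}\big)\|\varphi_k\|_3.
\]
Since $\sum e^{10d|k|}\|\varphi_k\|_3^2<\infty$, it follows that $\int_0^{T_*}\|\pa_t\mathcal{L}e\|_*^2\dd t\leq C\nu^{1/2}$. This and \eqref{eq:imp1} strictly improve \eqref{eq:boot} when $\nu$ is small. Therefore $T_*=1$.
\end{proof}

\subsection{Conclusion}\label{sec:conclusion}

We prove Theorems~\ref{thm:main} and~\ref{thm:NS}. The parameters are chosen in this order: the collar, the threshold $a$, the reference flow, the control time, the oscillation frequency, and finally the viscosity.

\paragraph{Step 1. The ideal trajectory.}
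By density, we may assume that $(u_1,\theta_1)\in\mathcal{V}\times\Cc(\D)$. Fix $Q$. Take $d\leq d_*$ so small that $\overline{Q}$ and the supports of the four data lie in $\D'$. Let $a$ be given by Theorem~\ref{thm:limit}. For each sufficiently small $T$, apply Theorem~\ref{thm:vertical} with $\delta=T$ and accuracy $\varepsilon/2$. It provides a smooth solution $(\bar u,\vartheta)$ to \eqref{eq:ideal}, with forces $(he_2,\eta^\sharp)$, that satisfies \eqref{eq:goal} and \eqref{eq:quiet}.

\paragraph{Step 2. Absorbing the vertical force.}
As in \cite{NR,R1}, a vertical force can be made part of the temperature. Set
\[
\bar\theta=\vartheta+h,\qquad \bar\eta=\eta^\sharp+\pa_th+(\bar u\cdot\nabla)h\in\Cc(Q\times(0,1)).
\]
Then $(\bar u,\bar\theta)$ solves \eqref{eq:ideal} with forces $(0,\bar\eta)$. It has the same initial and final values as $(\bar u,\vartheta)$, and it satisfies the hypotheses of Theorem~\ref{thm:limit}.

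\paragraph{Step 3. Scaling.}
Define the control $\eta(x,t)=T^{-3}\bar\eta(x,t/T)$, which does not depend on $\nu$ or $\tau$. Let $(u,\theta)$ be the corresponding solution to \eqref{eq:B}. Then $(Tu(x,Tt),T^2\theta(x,Tt))$ solves \eqref{eq:B} on $[0,1]$, with viscosity $T\nu$, diffusivity $T\tau$, heat source $\bar\eta$, and initial value $(Tu_0,T^2\theta_0)$. Theorem~\ref{thm:limit} gives
\[
\|u(\cdot,T)-u_1\|+\|\theta(\cdot,T)-\theta_1\|\leq\varepsilon/2+C\nu^{1/4},
\]
which is less than $\varepsilon$ for all small $\nu$.

For Theorem~\ref{thm:NS}, take $\theta_0=\theta_1=0$, so that $\vartheta\equiv0$ and $\eta^\sharp=0$. Skip Step 2 and apply Theorem~\ref{thm:limit} with $f=he_2$. The control is then $T^{-2}h(x,t/T)$.

\paragraph{Step 4. Long control times.}
If the initial state is zero, we leave the fluid at rest until shortly before time $T$, and then apply the control above. If the target is zero, we first steer the state, in a short time, to within $\varepsilon/(2+T)$ of zero, and then switch the control off. From then on, $\|\theta\|$ does not increase and $\frac{\mathrm{d}}{\mathrm{d}t}\|u\|\leq\|\theta\|$, whatever $\nu$ and $\tau$ are. The state is thus within $\varepsilon$ of zero at time $T$. This completes the proof of both theorems. \qed

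\begin{thebibliography}{99}\small

\bibitem{AS} A.~A. Agrachev and A.~V. Sarychev, \emph{Controllability of 2D Euler and Navier--Stokes equations by degenerate forcing}, Comm. Math. Phys. 265 (2006), 673--697.

\bibitem{BNNT} C. Bardos, T.~T. Nguyen, T.~T. Nguyen, and E.~S. Titi, \emph{The inviscid limit for the 2D Navier--Stokes equations in bounded domains}, Kinet. Relat. Models 15 (2022), 317--340.

\bibitem{Carreno} N. Carre\~no, \emph{Local controllability of the $N$-dimensional Boussinesq system with $N-1$ scalar controls in an arbitrary control domain}, Math. Control Relat. Fields 2 (2012), 361--382.

\bibitem{CFLMS} F.~W. Chaves-Silva, E. Fern\'andez-Cara, K. Le Balc'h, J.~L.~F. Machado, and D.~A. Souza, \emph{Global controllability of the Boussinesq system with Navier-slip-with-friction and Robin boundary conditions}, SIAM J. Control Optim. 61 (2023), 484--510.

\bibitem{Chemin} J.-Y. Chemin, \emph{Le syst\`eme de Navier--Stokes incompressible soixante dix ans apr\`es Jean Leray}, S\'emin. Congr. 9, Soc. Math. France, 2004, 99--123.

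\bibitem{CoronE} J.-M. Coron, \emph{On the controllability of 2-D incompressible perfect fluids}, J. Math. Pures Appl. 75 (1996), 155--188.

\bibitem{CoronNS} J.-M. Coron, \emph{On the controllability of the 2-D incompressible Navier--Stokes equations with the Navier slip boundary conditions}, ESAIM Control Optim. Calc. Var. 1 (1996), 35--75.

\bibitem{CMS} J.-M. Coron, F. Marbach, and F. Sueur, \emph{Small-time global exact controllability of the Navier--Stokes equation with Navier slip-with-friction boundary conditions}, J. Eur. Math. Soc. 22 (2020), 1625--1673.

\bibitem{CMSZ} J.-M. Coron, F. Marbach, F. Sueur, and P. Zhang, \emph{Controllability of the Navier--Stokes equation in a rectangle with a little help of a distributed phantom force}, Ann. PDE 5 (2019), Art. 17.

\bibitem{FTZ} M. Fei, T. Tao, and Z. Zhang, \emph{On the zero-viscosity limit of the Navier--Stokes equations in $\R^3_+$ without analyticity}, J. Math. Pures Appl. 112 (2018), 170--229.

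\bibitem{FGIP} E. Fern\'andez-Cara, S. Guerrero, O.~Yu. Imanuvilov, and J.-P. Puel, \emph{Some controllability results for the $N$-dimensional Navier--Stokes and Boussinesq systems with $N-1$ scalar controls}, SIAM J. Control Optim. 45 (2006), 146--173.

\bibitem{FSS} E. Fern\'andez-Cara, M.~C. Santos, and D.~A. Souza, \emph{Boundary controllability of incompressible Euler fluids with Boussinesq heat effects}, Math. Control Signals Systems 28 (2016), Art. 7.

\bibitem{GH} O. Glass and T. Horsin, \emph{Approximate Lagrangian controllability for the 2-D Euler equation. Application to the control of the shape of vortex patches}, J. Math. Pures Appl. 93 (2010), 61--90.

\bibitem{Grenier} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000), 1067--1091.

\bibitem{KVW} I. Kukavica, V. Vicol, and F. Wang, \emph{The inviscid limit for the Navier--Stokes equations with data analytic only near the boundary}, Arch. Ration. Mech. Anal. 237 (2020), 779--827.

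\bibitem{LSZ} J. Liao, F. Sueur, and P. Zhang, \emph{Global controllability of the Navier--Stokes equations in the presence of curved boundary with no-slip conditions}, J. Math. Fluid Mech. 24 (2022), Art. 71.

\bibitem{Lions} J.-L. Lions, \emph{On the controllability of distributed systems}, Proc. Natl. Acad. Sci. USA 94 (1997), 4828--4835.

\bibitem{Maekawa} Y. Maekawa, \emph{On the inviscid limit problem of the vorticity equations for viscous incompressible flows in the half-plane}, Comm. Pure Appl. Math. 67 (2014), 1045--1128.

\bibitem{NR} V. Nersesyan and M. Rissel, \emph{Global controllability of Boussinesq flows by using only a temperature control}, arXiv:2404.09903.

\bibitem{R1} M. Rissel, \emph{Global controllability of Boussinesq channel flows only through the temperature}, arXiv:2411.02200.

\bibitem{R2} M. Rissel, \emph{Controllability of Boussinesq flows driven by finite-dimensional and physically localized forces}, arXiv:2506.19764.

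\bibitem{SC} M. Sammartino and R.~E. Caflisch, \emph{Zero viscosity limit for analytic solutions of the Navier--Stokes equation on a half-space. II}, Comm. Math. Phys. 192 (1998), 463--491.

\bibitem{Serrin} J. Serrin, \emph{On the interior regularity of weak solutions of the Navier--Stokes equations}, Arch. Ration. Mech. Anal. 9 (1962), 187--195.

\bibitem{Temam75} R. Temam, \emph{On the Euler equations of incompressible perfect fluids}, J. Funct. Anal. 20 (1975), 32--43.

\bibitem{Temam82} R. Temam, \emph{Behaviour at time $t=0$ of the solutions of semilinear evolution equations}, J. Differential Equations 43 (1982), 73--92.

\bibitem{Temam01} R. Temam, \emph{Navier--Stokes equations. Theory and numerical analysis}, AMS Chelsea Publishing, 2001.

\bibitem{VY} A.~F. Vasseur and J. Yang, \emph{Boundary vorticity estimates for Navier--Stokes and application to the inviscid limit}, arXiv:2110.02426.

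\bibitem{WWZ} C. Wang, Y. Wang, and Z. Zhang, \emph{Zero-viscosity limit of the Navier--Stokes equations in the analytic setting}, Arch. Ration. Mech. Anal. 224 (2017), 555--595.

\bibitem{ZZ} P. Zhang and Z. Zhang, \emph{Long time well-posedness of Prandtl system with small and analytic initial data}, J. Funct. Anal. 270 (2016), 2591--2615.

\end{thebibliography}
\end{document}
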